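\documentclass[oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{A Furstenberg intersection theorem for non-homogeneous Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E,F\subseteq\R$ be self-similar sets with the open set condition and algebraic contraction ratios, such that no product of ratios of $E$ is a product of ratios of $F$. Then $\dim(g(E)\cap F)\le\max\{0,\dim E+\dim F-1\}$ for every $C^1$ diffeomorphism $g$. The same bound holds without any arithmetic hypothesis when $E$ is the set of numbers with partial quotients in a given finite set. As a consequence we obtain the analogue of Furstenberg's intersection conjecture for multiplication by an integer and the Gauss map with bounded partial quotients.
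\end{abstract}

\maketitle

\section{Introduction}

\noindent This paper belongs to the study of how little two unrelated numeration systems can have in common. For finite automata the basic result is Cobham's theorem \cite{Cobham}. For dimension it is the intersection conjecture of Furstenberg \cite{Furstenberg}, proved by Shmerkin \cite{Shmerkin} and Wu \cite{Wu}: if $E$ and $F$ are closed sets invariant under multiplication modulo $1$ by two multiplicatively independent integers, then
\begin{equation}\label{eq:main}
\dim\big(g(E)\cap F\big)\le\max\{0,\dim E+\dim F-1\}
\end{equation}
for every non-constant affine map $g$. See Austin \cite{Austin} for another proof. The result extends to self-similar sets that are \textbf{homogeneous}, meaning that all defining maps of the set have the same contraction ratio. Algom, Hochman and Wu \cite[Section 1]{AHW} point out that the non-homogeneous case is completely open. Here we settle it for algebraic ratios. Throughout, $\dim$ denotes upper box dimension. It agrees with Hausdorff dimension for self-similar sets, so our bounds also hold for Hausdorff dimension. Contraction ratios are taken in absolute value.

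\begin{thmA}
Let $E,F\subseteq\R$ be self-similar sets satisfying the open set condition. Suppose that their contraction ratios are algebraic, and that no non-empty product of ratios of $E$ equals a non-empty product of ratios of $F$. Then \eqref{eq:main} holds for every $C^1$ diffeomorphism $g$ of $\R$.
\end{thmA}

\noindent Algebraicity enters only through a Diophantine condition, stated in Definition \ref{def:poly}. This condition also holds for Lebesgue almost every choice of ratios, and for all independent homogeneous pairs. It excludes some extremely well approximable transcendental ratios, and for those we leave the problem open.\newline

\noindent For sums of Cantor sets the corresponding dimension formula is known without homogeneity, by Peres and Shmerkin \cite{PS} and Hochman and Shmerkin \cite{HS}. There one needs a lower bound, and may therefore pass to large homogeneous subsets. This is of no help for an upper bound on an intersection. Feng, Huang and Rao \cite{FHR} reduce the strict inequality $\dim(E\cap F)<\min\{\dim E,\dim F\}$ to the non-existence of affine embeddings. In \cite{AHW} this strict inequality is obtained for strongly separated sets with algebraic ratios, when the logarithms of the two lists of ratios span independent $\Q$-vector spaces. Theorem A replaces an unspecified drop in dimension by the conjectured one, under a weaker hypothesis. For example, it applies when $E$ has ratios $\frac14,\frac1{12}$ and $F$ has ratio $\frac13$, although $\log 3=\log12-\log4$.\newline

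\noindent Continued fractions give the most classical non-homogeneous Cantor sets. For them no arithmetic hypothesis is needed at all.

\begin{thmB}
Let $E\subseteq(0,1)$ be a set of irrationals with uniformly bounded partial quotients that is mapped into itself by the Gauss map. Let $F$ be either a self-similar set satisfying the open set condition, or a subset of $[0,1)$ mapped into itself by $x\mapsto px\bmod 1$ for an integer $p\ge2$. Then \eqref{eq:main} holds for every $C^1$ diffeomorphism $g$ of $\R$.
\end{thmB}

\noindent For closed invariant sets, the dimensions on the right of \eqref{eq:main} are again Hausdorff dimensions \cite{GP}. As an illustration, the numbers with all partial quotients in $\{1,2\}$ form a set of dimension $0.5312\ldots$ \cite{JP}. Hence those that also lie in the middle-thirds Cantor set form a set of dimension less than $0.163$. Einsiedler, Fishman and Shapira \cite{EFS} show that almost every point of the Cantor set has unbounded partial quotients, and Simmons and Weiss \cite{SW} show that almost every point is generic for the Gauss measure. To our knowledge, the bound \eqref{eq:main} was not known for these sets.\newline

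\noindent Our strategy has a parallel in the proof of the Cobham theorem for real bases of Hieronymi, Manthe and Schulz \cite[Section 5]{HMS}, which builds on Boigelot, Brusten and Bruy\`ere \cite{BBB} and Krebs \cite{Krebs}. In that argument, two places where an automaton is in the same state are compared by a dilation that is close to, but different from, a power of the base. The discrepancy is a short non-zero local period, and such periods spread until the set is trivial. We consider a thin tube that meets $E\times F$ too often. The two places correspond to two pieces of $E\times F$ of the same shape inside the tube. Independence keeps the slope of the tube away from the values at which their projections coincide, so the projections differ by a short non-zero translation (Section \ref{sec:sep}). There is no finite automaton, but a stationary process has approximately finite memory. It therefore forgets which piece was entered, and the translation acts as an approximate local period of the projected measure. This forces that measure to have full dimension (Section \ref{sec:mainarg}).\newline

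\noindent Several ingredients are borrowed. The passage from a tube to a stationary process is due to Furstenberg \cite{Furstenberg}. Full dimension is obtained from the inverse theorem of Hochman \cite{Hochman}, and comparing the scales $2^{-n}$ and $2^{-Rn}$ is the scheme of that paper. Separation for typical slopes is used in \cite{Shmerkin}, and Baker's theorem is used to spread out slopes in \cite{AHW}. The closest relative of Proposition \ref{prop:main} is the theorem of Jordan and Rapaport \cite{JR} on ergodic measures on a single self-similar set, which they deduce from Shmerkin's $L^q$ estimates. We use neither those estimates nor unique ergodicity of the dynamics of the slope. The latter is what fails for non-homogeneous sets.

\section{Preliminaries}

\noindent Logarithms are to base $2$. For $t\in\R$ we write $[t]_n:=\lfloor 2^nt\rfloor$. The \textbf{type} of a finite word records how often each letter occurs in it. An \textbf{antichain} is a set of words none of which is a proper prefix of another.

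\subsection{Iterated function systems}
For $k\in\N_{>0}$ let $\chi_k(x):=1/(k+x)$. For a string $w=w_1\cdots w_\ell$ of positive integers, let $\chi_w:=\chi_{w_1}\circ\dots\circ\chi_{w_\ell}$, and let $\overline w$ be the reversed string.

\begin{defn}
A \textbf{system} is a finite non-empty family $\Phi=(\phi_i)_{i\in I}$ of maps from $[0,1]$ to $[0,1]$ of one of the following two kinds.
\begin{enumerate}
\item An \textbf{affine system}: each $\phi_i$ is affine with $0<|\phi_i'|<1$, and there is a non-empty bounded open set $U\subseteq\R$ such that the $\phi_i(U)$ are disjoint subsets of $U$.
\item A \textbf{continued fraction system}: $I\subseteq\N_{>0}^m$ for some $m\ge2$, and $\phi_i=\chi_i$.
\end{enumerate}
\end{defn}

\noindent For $u\in I^*$ we let $\phi_u$ be the corresponding composition and $\|\phi_u\|:=\max_{[0,1]}|\phi_u'|$. The \textbf{attractor} of $\Phi$ is the set of points coded by infinite words. Up to an affine change of coordinates, every self-similar subset of $\R$ with the open set condition is the attractor of an affine system. The following facts are standard; see Falconer \cite{Falconer}. Parts (2) and (3) come from the disjointness of the sets $\phi_u(U)$ along an antichain, where $U=(0,1)$ for continued fractions.

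\begin{fact}\label{fact:osc}
Let $\Phi$ be a system with attractor $E$.
\begin{enumerate}
\item The Hausdorff dimension of $E$ equals $\dim E$.
\item For every $K$ there is $K'$ with the following property. If $r>0$ and all words $u$ in an antichain satisfy $r/K\le\|\phi_u\|\le Kr$, then an interval of length $r$ meets $\phi_u([0,1])$ for at most $K'$ of them.
\item If $\Phi$ is affine, there is $c>0$ such that $|\phi_u(0)-\phi_{u'}(0)|\ge c\|\phi_u\|$ for all distinct words $u,u'$ of the same type.
\end{enumerate}
\end{fact}

\begin{fact}\label{fact:cf}
For every $A$ there is $c>0$ with the following property. If two irrationals in $(0,1)$ have all partial quotients at most $A$, and differ in one of the first $\ell$ of them, then their distance is at least $c^\ell$.
\end{fact}

\subsection{Independence of ratios}

\begin{defn}\label{def:poly}
Two affine systems $\Phi,\Psi$ are \textbf{polynomially independent} if there is $D>0$ such that, for infinitely many $N\in\N$,
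\[
\big|\log\|\phi_u\|-\log\|\psi_v\|\big|\ge N^{-D}
\]
for all non-empty words $u,v$ of length at most $N$.
\end{defn}

\begin{fact}[Baker--Feldman, see {\cite[Theorem 3.1]{Baker}}]\label{fact:baker}
Let $r_1,\dots,r_k$ be positive algebraic numbers. There is $D$ such that for all $N\ge2$ and all integers $n_i$ with $|n_i|\le N$, the number $\sum_i n_i\log r_i$ is either zero or at least $N^{-D}$ in absolute value.
\end{fact}

\begin{lem}\label{lem:poly}
Two affine systems are polynomially independent in each of the following cases:
\begin{enumerate}
\item their ratios satisfy the hypotheses of Theorem A,
\item the tuple of all their ratios lies outside a certain Lebesgue null set,
\item they are homogeneous, with ratios $\alpha,\beta$ such that $\log\alpha/\log\beta\notin\Q$.
\end{enumerate}
\end{lem}
\begin{proof}
Case (1) is immediate from Fact \ref{fact:baker}. By the Borel--Cantelli lemma, almost every $x\in\R^k$ satisfies $\inf\{|n|^{k+1}|n\cdot x| : 0\ne n\in\Z^k\}>0$, which gives (2). For (3), let $q$ be the denominator of a convergent of $\omega:=\log\alpha/\log\beta$. Then $|a\omega-b|\ge 1/(2q)$ for all integers $a,b$ with $1\le a<q$, so we can take $D=2$ and $N=q-1$ for large $q$.
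\end{proof}

\subsection{Entropy and a theorem of Hochman}
We write $H(X\mid\mc A)$ for conditional Shannon entropy. We freely use the chain rule, and the bound $H(X\mid\mc A)\le\log K$ when $\mc A$ determines $X$ up to $K$ possibilities. For a probability measure $\mu$ on $\R$, let $H_n(\mu)$ be the entropy of $[t]_n$ when $t$ has law $\mu$.

\begin{fact}\label{fact:usc}
Let $X$ take values in a finite set and $Y$ in a compact metric space. Then $H(X\mid Y)$ is a concave and upper semicontinuous function of the joint law of $(X,Y)$.
\end{fact}

\noindent Indeed, it is the infimum of $\Ex[-\log p(X\mid Y)]$ over continuous, strictly positive probability kernels $p$. The only deep result on entropy that we need is the inverse theorem. It is stated in \cite{Hochman} for measures on $[0,1]$ and in terms of components. The form below follows by rescaling and averaging over components.

\begin{fact}[{\cite[Theorem 2.7]{Hochman}}]\label{fact:inverse}
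For all $\eps>0$ and $m\in\N_{>0}$ there is $\delta>0$ such that the following holds for all sufficiently large $k$. Let $\mu,\nu$ be probability measures on $[-2,2]$ with $H_k(\mu*\nu)<H_k(\mu)+\delta k$. Then all but at most $\eps k$ of the indices $0\le i<k$ satisfy
\[
H_{i+m}(\mu)-H_i(\mu)\ge(1-\eps)m\quad\text{or}\quad H_{i+m}(\nu)-H_i(\nu)\le\eps m.
\]
\end{fact}

\section{Magnification}\label{sec:mag}

\noindent In this section we encode the process of zooming in on $E\times F$ along a curve. Fix a system $\Phi$ of either kind with attractor $E$, and an affine system $\Psi$ with attractor $F$.

\subsection{States and steps}
For $a\ne0$ and $q\in[0,1]$ let $G_{a,q}(x):=ax/(1+qx)$. When $\Phi$ is affine, we only allow $q=0$. A direct computation shows that for every word $u$
\[
G_{a,q}\circ\phi_u-G_{a,q}(\phi_u(0))=G_{a(u),q(u)},
\]
where
\[
(a(u),q(u))=\begin{cases}(a\phi_u',\,0)&\text{if $\Phi$ is affine,}\\ (a\chi_{\overline u}'(q),\,\chi_{\overline u}(q))&\text{otherwise.}\end{cases}
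\]
In the second case $u$ is read as a string of integers. For $b\neq0$ we put $b(v):=b\psi_v'$. These formulas have three consequences.
\begin{enumerate}
\item[(D1)] We have $\frac14|a|\,\|\phi_u\|\le|a(u)|\le|a|\,\|\phi_u\|$.
\item[(D2)] There are $0<\lambda_0\le\lambda_1<1$ such that appending a letter to $u$, or to $v$, multiplies $|a(u)|$, or $|b(v)|$, by a factor in $[\lambda_0,\lambda_1]$.
\item[(D3)] Both $q(u)$ and $\log|a(u)/a|$ are Lipschitz functions of $q$, with a constant independent of $u$.
\end{enumerate}

\noindent Fix $\lambda\in(0,\lambda_0]$. A \textbf{state} is a triple $\theta=(a,q,b)$ with $\lambda\le|a|,|b|\le1$ and $q$ as above. Let $\Theta_\lambda$ be the compact set of states, and set
\[
\pi_\theta(x,y):=G_{a,q}(x)+by.
\]
For a pair of words $\xi=(u,v)$ let $\theta\cdot\xi:=(2a(u),q(u),2b(v))$. Then
\begin{equation}\label{eq:renorm}
\pi_\theta(\phi_u(x),\psi_v(y))=\pi_\theta(\phi_u(0),\psi_v(0))+\tfrac12\pi_{\theta\cdot\xi}(x,y).
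\end{equation}
We call $\xi$ a \textbf{step at $\theta$} if $|2a(u)|\le1<|2a(u')|$ for every proper prefix $u'$ of $u$, and likewise for $b$ and $v$. (If $u$ is empty, the condition is just $|2a|\le1$.) By (D2) we then have $\theta\cdot\xi\in\Theta_\lambda$, and all steps lie in a finite set $\Sigma$.

\begin{defn}
Let $\Omega$ be the set of sequences $(\theta_n,\xi_n)_{n\in\Z}$ in $\Theta_\lambda\times\Sigma$ such that, for all $n$, the pair $\xi_{n+1}$ is a step at $\theta_n$ and $\theta_{n+1}=\theta_n\cdot\xi_{n+1}$. A \textbf{magnification process} on $\Theta_\lambda$ is a probability measure $\Prob$ on $\Omega$ that is invariant under the shift $S$.
\end{defn}

\noindent We write $\theta_n=(a_n,q_n,b_n)$ and $\xi_i^j=(\xi_i,\dots,\xi_j)$. The \textbf{words of} $\xi_i^j$ are the two words obtained by concatenating its first components and its second components. From now on $C$ denotes a constant that depends only on $\Phi,\Psi,\lambda$ and may change from line to line.

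\begin{lem}\label{lem:words}
Consider a sequence in $\Omega$, and let $u,v$ be the words of $\xi_{n+1}^{n+m}$.
\begin{enumerate}
\item Both $\|\phi_u\|$ and $\|\psi_v\|$ lie in $[2^{-m}/C,\,C2^{-m}]$. The words have length at most $Cm$, and are non-empty if $m\ge C$.
\item For fixed $\theta_n$ and $m$, the possible words $u$ form an antichain, as do the possible words $v$. Moreover $(\theta_n,u,v)$ determines $\xi_{n+1}^{n+m}$.
\item If $\xi_{n+1}^{n+m}$ is known and $\theta_n$ is known to within $\eta$, then $\theta_{n+m}$ is known to within $C\eta$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $|a_{n+m}|=2^m|a_n(u)|\in[\lambda,1]$, so (1) follows from (D1) and (D2). By the definition of a step, $2^m|a_n(u')|>1$ for every proper prefix $u'$ of $u$. Applying this for each $m$ gives (2). Part (3) follows from (D3).
\end{proof}

\noindent The infinite words of $\xi_{n+1}^\infty$ code a point $z_n=(x_n,y_n)\in E\times F$. Set
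\[
t_n:=\pi_{\theta_n}(z_n)\in[-2,2],\qquad t:=t_0,\qquad c_n:=\pi_{\theta_0}(\phi_u(0),\psi_v(0)),
\]
where $u,v$ are the words of $\xi_1^n$. By \eqref{eq:renorm},
\begin{equation}\label{eq:split}
t=c_n+2^{-n}t_n\qquad(n\ge0).
\end{equation}
Let $\mc P_n$ be the $\sigma$-algebra generated by $(\theta_j,\xi_j)_{j\le n}$. For $n\geq0$ it is generated by $\mc P_0$ and $\xi_1^n$, and $c_n$ is $\mc P_n$-measurable.

\subsection{Three entropies}
Let $\Prob$ be a magnification process, and let $\kappa_n$ be the conditional law of $t_n$ given $\mc P_n$. Define
\[
h:=H(\xi_1\mid\mc P_0),\qquad s:=H(\xi_1\mid\mc P_0,t),\qquad L_n:=H([t]_n\mid\mc P_0)=\Ex H_n(\kappa_0).
\]
Thus $h$ is the total entropy, $s$ is the entropy along the level curves of $\pi_{\theta_0}$, and $L_n$ measures the projection.

\begin{lem}\label{lem:entropies}
\begin{enumerate}
\item We have $H(\xi_1^n\mid\mc P_0)=nh$ and $H(\xi_1^n\mid\mc P_0,t)=ns$.
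\item For all $i,m\geq 0$, almost surely
\begin{equation}\label{eq:super}
H_{i+m}(\kappa_0)-H_i(\kappa_0)\ge\Ex[H_m(\kappa_i)\mid\mc P_0]-C.
\end{equation}
\item The limit $f:=\lim_n L_n/n$ exists, and $f\le1$.
\item We have $s+f\le h\le\dim E+\dim F$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:split}, the data $(\mc P_0,\xi_1^j,t)$ and $(\mc P_j,t_j)$ generate the same $\sigma$-algebra. So (1) follows from the chain rule and stationarity.

For (2), work conditionally on $\mc P_0$. The left side is the entropy of $[t]_{i+m}$ given $[t]_i$, and conditioning further on $\xi_1^i$ can only decrease it. Given $\xi_1^i$, the variable $[t]_i$ takes boundedly many values, and $[t]_{i+m}$ and $[t_i]_m$ determine each other up to boundedly many values. This proves \eqref{eq:super}. Taking expectations gives $L_{i+m}\ge L_i+L_m-C$. Since also $L_n\le n+C$, we obtain (3).

As $\mc P_0$ and $\xi_1^n$ determine $[t]_n$ up to boundedly many values,
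\[
L_n\le H(\xi_1^n\mid\mc P_0)-H(\xi_1^n\mid\mc P_0,[t]_n)+C\le nh-ns+C.
\]
Finally, by Lemma \ref{lem:words} and Fact \ref{fact:osc}(2), for fixed $\theta_0$ the number of possible $\xi_1^n$ is at most $C$ times the product of the covering numbers of $E$ and $F$ at scale $2^{-n}$. This gives (4).
\end{proof}

\subsection{From tubes to processes}
For $\theta\in\Theta_\lambda$, $t^*\in\R$ and $N\in\N$ define the \textbf{tube}
\[
T(\theta,t^*,N):=\{z\in E\times F \ : \ |\pi_\theta(z)-t^*|\le2^{-N}\}.
\]
The next proposition is Furstenberg's construction. We add a random dilation in order to avoid ties in the definition of a step.

\begin{prop}\label{prop:tubes}
Let $s_0>0$. Suppose that for infinitely many $N$ some tube $T(\theta^N,t^N,N)$ with $\theta^N\in\Theta_\lambda$ contains a $2^{-N}$-separated set $Z_N$ with at least $2^{s_0N}$ elements. Then there is an ergodic magnification process on $\Theta_{\lambda/2}$ with $s\ge s_0$.
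\end{prop}
\begin{proof}
Fix an infinite code for every point of $E$ and of $F$. Given such an $N$, write $\theta^N=(a,q,b)$. Choose $z$ uniformly in $Z_N$. Independently, choose $\zeta\in[\frac12,1]$ with $\log\zeta$ uniform, and set $\theta_0:=(\zeta a,q,\zeta b)$. Reading the two codes of $z$ step by step defines $\xi_n$ and $\theta_n$ for all $n\ge1$. Give all remaining coordinates fixed values, and call the resulting random sequence $\omega$. For $0\le n<N$ set $t_n^*:=2^n(\zeta t^N-c_n)$. By \eqref{eq:split} we have $|t_n^*-t_n|\le2^{n-N}$.

Let $Q_N$ be the law of $(S^n\omega,t_n^*)$, where $n$ is uniform in $\{0,\dots,N-1\}$. Let $Q$ be a limit point of these laws on the compact space $(\Theta_{\lambda/2}\times\Sigma)^\Z\times[-3,3]$, and let $\Prob$ be its first marginal. Then $\Prob$ is shift-invariant. On the closed set where $\theta_{n+1}=\theta_n\cdot\xi_{n+1}$ for all $n\ge0$, the function $t_0$ is continuous. Hence the second coordinate equals $t_0$ almost surely under $Q$.

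We check that $\Prob(\Omega)=1$. The equations and the weak inequalities defining $\Omega$ pass to the limit. For the strict inequalities, note that the numbers compared with $1$ at time $n$ have the form $\zeta2^{n+1}|a(w)|$ or $\zeta2^{n+1}|b(w)|$, where $w$ is a prefix of one of the codes of $z$. By (D2) and the choice of $\zeta$, the probability that one of them has logarithm in $(-\eta,\eta)$ is at most $C\eta$. So equality with $1$ has probability zero in the limit.

The non-positive coordinates of $S^n\omega$ and the number $t_n^*$ are functions of $\zeta$ and $\xi_1^n$. By Fact \ref{fact:usc}, along the subsequence defining $Q$,
\[
s\ge\limsup_N\frac1N\sum_{n<N}H(\xi_{n+1}\mid\zeta,\xi_1^n)=\limsup_N\frac1NH(\xi_1^N\mid\zeta).
\]
The words of $\xi_1^N$ confine $z$ to a set of diameter at most $C2^{-N}$, which contains boundedly many points of $Z_N$. Thus $s\ge s_0$. Finally, every invariant set is $\mc P_0$-measurable modulo null sets. So $s$ is the average of the corresponding quantities for the ergodic components of $\Prob$, and one of these is at least $s_0$.
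\end{proof}

\section{The main argument}\label{sec:mainarg}

\noindent Throughout this section $\Prob$ is an ergodic magnification process. Let $\tau_n$ be the random variable that records the cell containing $\theta_n$ in a grid of mesh $1/n$, together with the types of the two words of $\xi_1^n$. It is $\mc P_n$-measurable and takes polynomially many values, so $H(\tau_n)=O(\log n)$. For an integer $R\ge2$ set
\[
\mc B_{n,R}:=\sigma\big(\mc P_0,\tau_n,\xi_{n+1}^{Rn}\big).
\]
Given $\mc B_{n,R}$, the different values of $\xi_1^n$ correspond to pieces of $E\times F$ of nearly the same shape, in which the same path is followed afterwards. Our goal is to show that, unless the projection has full dimension, looking at $t$ down to the scale $2^{-Rn}$ does not tell these pieces apart.

\begin{prop}\label{prop:main}
Suppose $f<1$. Then for every $R\ge2$
\[
H\big(\xi_1^n\mid[t]_{Rn},\mc B_{n,R}\big)\ge sn-o(n).
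\]
\end{prop}

\subsection{Finite memory}
The following lemma takes the place of the finite set of states of an automaton.

\begin{lem}\label{lem:memory}
Let $V$ be a random variable on $\Omega$ with finitely many values, and let $p_i$ be the conditional law of $V\circ S^i$ given $\mc P_i$. For every $\eta>0$ there is $M$ such that for all $n\ge M$, all $i\ge n+M$, and every $\sigma$-algebra $\mc A$ with $\sigma(\tau_n,\xi_{n+1}^i)\subseteq\mc A\subseteq\mc P_i$,
\[
\Ex\big\|p_i-\Ex[p_i\mid\mc A]\big\|_1\le\eta.
\]
\end{lem}
\begin{proof}
For large $M_0$, the $\mc P_0$-measurable vector $p_0$ is within $\eta/4$ in $L^1$ of a continuous function of $(\theta_j,\xi_j)_{-M_0<j\le0}$. By stationarity, $p_i$ is equally close to the same function of $(\theta_j,\xi_j)_{i-M_0<j\le i}$. Suppose $i\ge n+M_0$. Then $\tau_n$ and $\xi_{n+1}^i$ determine these $\xi_j$ exactly, and these $\theta_j$ to within $C/n$ by Lemma \ref{lem:words}(3). By uniform continuity, for large $n$ the vector $p_i$ is within $\eta/2$ in $L^1$ of an $\mc A$-measurable one. The claim follows, since conditional expectation is a contraction on $L^1$.
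\end{proof}

\begin{lem}\label{lem:forget}
For every $R\ge2$ we have $H(\xi_1^n\mid\mc B_{n,R})\ge nh-o(n)$.
\end{lem}
\begin{proof}
Let $\eps>0$. Apply Lemma \ref{lem:memory} with $V=\xi_1$. By continuity of entropy there is $M$ such that $H(\xi_{i+1}\mid\tau_n,\xi_{n+1}^i)\le h+\eps$ whenever $n\ge M$ and $i\ge n+M$. Summing over $i$ and using that $\eps$ is arbitrary, we get
\[
H(\xi_{n+1}^{Rn}\mid\mc P_0,\tau_n)\le(R-1)nh+o(n).
\]
Now subtract this from $H(\xi_1^{Rn}\mid\mc P_0,\tau_n)\ge Rnh-O(\log n)$.
\end{proof}

\subsection{Growth under convolution}
Next we show that a projection of dimension less than $1$ has few approximate periods.

\begin{lem}\label{lem:growth}
Suppose $f<1$. For every $\eps>0$ there is $\delta>0$ such that the following holds for all sufficiently large $k$. With probability at least $1-\eps$, the measure $\kappa_0$ satisfies
\[
H_k(\kappa_0*\rho)\ge H_k(\kappa_0)+\delta k
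\]
for every probability measure $\rho$ on $[0,1]$ with $H_k(\rho)\ge\eps k$.
\end{lem}
\begin{proof}
Set $X_m:=H_m(\kappa_0)/m$ and $Y_{i,m}:=(H_{i+m}(\kappa_0)-H_i(\kappa_0))/m$. By \eqref{eq:super} and by telescoping,
\begin{equation}\label{eq:XY}
Y_{i,m}\ge\Ex[X_m\circ S^i\mid\mc P_0]-\frac Cm,\qquad \frac1k\sum_{i<k}Y_{i,m}=X_k+O\Big(\frac mk\Big).
\end{equation}
By the ergodic theorem, $\frac1k\sum_{i<k}X_m\circ S^i$ converges in $L^1$ to $L_m/m$, and so does its conditional expectation given $\mc P_0$. Hence
\[
\limsup_k\Ex(f-X_k)^+\le\big(f-L_m/m+C/m\big)^+
\]
for every $m$, and therefore $\Ex(f-X_k)^+\to0$. Since $\Ex X_k\to f$, we conclude that $X_k\to f$ in $L^1$.

Thus $\eta_m:=\Ex|X_m-f|+C/m$ tends to $0$. By the first part of \eqref{eq:XY} we have $\Ex(f-Y_{i,m})^+\le\eta_m$ for all $i$. By the second part, the average of $\Ex Y_{i,m}$ over $i<k$ tends to $f$. So
\[
\limsup_k\frac1k\sum_{i<k}\Ex(Y_{i,m}-f)^+\le\eta_m.
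\]
Let $\eps':=\min\{\eps/4,(1-f)/2\}$. By Markov's inequality we can fix $m$ so that for all large $k$, with probability at least $1-\eps$, at most $\eps'k$ indices $i<k$ satisfy $Y_{i,m}\ge1-\eps'$. Let $\delta$ be given by Fact \ref{fact:inverse} for $\eps'$ and $m$.

Suppose that this event occurs and that $H_k(\kappa_0*\rho)<H_k(\kappa_0)+\delta k$. Then all but at most $2\eps'k$ indices $i<k$ satisfy $H_{i+m}(\rho)-H_i(\rho)\le\eps'm$. At the remaining indices this difference is at most $m$. Summing over $i$ and dividing by $m$ yields $H_k(\rho)\le3\eps'k+O(m)$, which is less than $\eps k$ for large $k$.
\end{proof}

\subsection{Short translations}
We can now combine the two ingredients.

\begin{proof}[Proof of Proposition \ref{prop:main}]
Fix $R$, and write $\mc B:=\mc B_{n,R}$. Let $k$ be a positive integer. Let $M$ be given by Lemma \ref{lem:memory} for the variable $[t_0]_k$ and a sufficiently small $\eta=\eta(k)$, and let $n\ge\max\{M,2^k\}$. For $n+M\le i\le Rn-k$ set
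\[
\mc A_i:=\sigma\big(\mc P_0,\tau_n,\xi_{n+1}^i,[c_i]_i\big)\subseteq\mc P_i.
\]
Let $\rho_i$ be the conditional law, given $\mc A_i$, of the fractional part $\{2^ic_i\}$. This measure records the short translations that the first $n$ steps produce at the scale $2^{-i}$. We claim that there is a constant $C_1$, independent of $k$, such that
\begin{align}
L_{i+k}-L_i&\ge\Ex H_k(\kappa_i*\rho_i)-C_1,\label{eq:lower}\\
H\big([t]_{i+k}\mid[t]_i,\mc B\big)&\le\Ex H_k(\rho_i)+C_1.\label{eq:upper}
\end{align}
Put $U:=[\{2^ic_i\}]_k$ and $V:=[t_i]_k$. By \eqref{eq:split},
\begin{equation}\label{eq:digits}
[t]_{i+k}-2^k[c_i]_i-U-V\in\{0,1\},
\end{equation}
and $[t]_i$ and $[c_i]_i$ differ by a bounded amount.\newline

\noindent We first prove \eqref{eq:lower}. By the preceding remarks,
\[
L_{i+k}-L_i=H\big([t]_{i+k}\mid[t]_i,\mc P_0\big)\ge H(U+V\mid\mc A_i)-C.
\]
Let $r$ be the law of $U$ given $\mc A_i$, let $p$ be the law of $V$ given $\mc P_i$, and let $\overline p:=\Ex[p\mid\mc A_i]$. Since $U$ is $\mc P_i$-measurable, the joint law $\nu$ of $(U,V)$ given $\mc A_i$ is
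\[
\nu(j,j')=\Ex\big[\mathbf 1_{\{U=j\}}\,p(j')\mid\mc A_i\big].
\]
Therefore
\[
\Ex\|\nu-r\otimes p\|_1\le\Ex\|\nu-r\otimes\overline p\|_1+\Ex\|p-\overline p\|_1\le2\,\Ex\|p-\overline p\|_1\le2\eta.
\]
These laws live on a finite set depending only on $k$, and the entropy of the sum of the two coordinates is a continuous function of the law. So for $\eta$ small enough, $H(U+V\mid\mc A_i)$ is within $1$ of the expected entropy of $r*p$. The entropy of $r*p$ differs from $H_k(\kappa_i*\rho_i)$ by at most $1$. This proves \eqref{eq:lower}.

For \eqref{eq:upper}, note that $\mc B$ determines $\theta_i$ to within $C/n\le C2^{-k}$. It also determines $\xi_{i+1}^{i+k}$, and hence $z_i$ to within $C2^{-k}$. So it determines $V$ up to boundedly many values. By \eqref{eq:digits}, the left side of \eqref{eq:upper} is at most $H(U\mid[c_i]_i,\mc B)+C$. This is at most $H(U\mid\mc A_i)+C=\Ex H_k(\rho_i)+C$.\newline

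\noindent Now let $\eps>0$, and let $\delta$ be given by Lemma \ref{lem:growth}. Choose $k$ so large that the conclusion of that lemma holds, that $C_1\le\eps k$, and that
\[
fk-L_k+C_1+1\le\eps\delta k.
\]
We always have $H_k(\kappa_i*\rho_i)\ge H_k(\kappa_i)-1$, and $\kappa_i$ has the same distribution as $\kappa_0$. Writing $P_i:=\Prob(H_k(\rho_i)\ge\eps k)$, we deduce from \eqref{eq:lower} that
\[
L_{i+k}-L_i\ge L_k-C_1-1+\delta k(P_i-\eps)\ge fk+\delta k(P_i-2\eps).
\]
Sum this over $i=n+M+jk$ for $0\le j<J$, where $J$ is maximal with $n+M+Jk\le Rn$. The left side telescopes to $fJk+o(n)$. Hence $\sum_iP_i\le2\eps J+o(n)$. Since $\Ex H_k(\rho_i)\le\eps k+kP_i$, the chain rule and \eqref{eq:upper} give
\[
H\big([t]_{Rn}\mid[t]_n,\mc B\big)\le M+k+\sum_i\big(2\eps k+kP_i\big)\le4\eps Rn+o(n).
\]
As $\eps$ is arbitrary, the left side is $o(n)$. By Lemmas \ref{lem:forget} and \ref{lem:entropies}(4) we conclude that
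\begin{align*}
H\big(\xi_1^n\mid[t]_{Rn},\mc B\big)&\ge H(\xi_1^n\mid\mc B)-H([t]_n\mid\mc B)-H\big([t]_{Rn}\mid[t]_n,\mc B\big)\\
&\ge nh-L_n-o(n)\ge sn-o(n).\qedhere
\end{align*}
\end{proof}

\section{Separation}\label{sec:sep}

\noindent In this section we show that the translations between different pieces are not too short. This is the only place where the two kinds of systems need different arguments.

\begin{prop}\label{prop:sep}
Suppose that $\Phi$ and $\Psi$ are polynomially independent affine systems, or that $\Phi$ is a continued fraction system. Let $\Prob$ be an ergodic magnification process with $s>0$. Then there is $R\ge2$ such that
\[
\liminf_{n\to\infty}\frac1nH\big(\xi_1^n\mid[t]_{Rn},\mc B_{n,R}\big)=0.
\]
\end{prop}

\noindent We say that $\omega'\in\Omega$ is an \textbf{$n$-rival} of $\omega\in\Omega$ if the two sequences have the same non-positive coordinates and the same values of $\tau_n$, $\xi_{n+1}^{Rn}$ and $[t]_{Rn}$, but different values of $\xi_1^n$. It suffices to find $R$ such that, along a sequence of $n$, all $\omega$ that have an $n$-rival lie in an event $W_n$ with $\Prob(W_n)\to0$. Indeed, the entropy in question is then at most $1+n\,\Prob(W_n)\log\#\Sigma$.

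Let $\omega'$ be an $n$-rival of $\omega$. Unprimed symbols refer to $\omega$ and primed ones to $\omega'$. The words $u,v$ and $u',v'$ of the first $n$ steps satisfy $(u,v)\ne(u',v')$ by Lemma \ref{lem:words}(2). Moreover $u,u'$ have the same type, and so do $v,v'$. We have $|z_n-z_n'|\le C2^{-(R-1)n}$ and $|t-t'|\le2^{-Rn}$. Therefore
\begin{equation}\label{eq:rival}
\big|\pi_{\theta_0}(\phi_u(x_n),\psi_v(y_n))-\pi_{\theta_0}(\phi_{u'}(x_n),\psi_{v'}(y_n))\big|\le C2^{-Rn}.
\end{equation}
All four words have length at most $Cn$. So there is $K\geq 1$ such that at most $2^{Kn}$ quadruples $(u,v,u',v')$ can occur. Neither $C$ nor $K$ depends on $R$.

\subsection{Self-similar sets}
Here the point is that the slope cannot concentrate.

\begin{proof}[Proof of Proposition \ref{prop:sep} for affine $\Phi$]
Let $\gamma_j:=\log|a_j/b_j|$. Let $D$ be as in Definition \ref{def:poly}, and let $N$ be one of the infinitely many integers given there. For $i<j$ we have $\gamma_j-\gamma_i=\log\|\phi_w\|-\log\|\psi_{\tilde w}\|$, where $w,\tilde w$ are the words of $\xi_{i+1}^j$. By Lemma \ref{lem:words}(1), it follows that $|\gamma_j-\gamma_i|\ge N^{-D}$ whenever $C\le j-i\le N/C$. Hence an interval $I$ of length less than $N^{-D}$ contains $\gamma_j$ for boundedly many $j\in[0,N/C]$. By stationarity,
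\begin{equation}\label{eq:spread}
\Prob(\gamma_0\in I)\le C/N.
\end{equation}

Fix an integer $R\ge2KD+2$ and set $n:=\lfloor(\log N)/(2K)\rfloor$. Suppose that $\omega$ has an $n$-rival. Maps of the same type have the same linear part, so \eqref{eq:rival} becomes
\[
|a_0\Delta_1+b_0\Delta_2|\le C2^{-Rn},\qquad\Delta_1:=\phi_u(0)-\phi_{u'}(0),\quad\Delta_2:=\psi_v(0)-\psi_{v'}(0).
\]
By Fact \ref{fact:osc}(3), one of $|\Delta_1|,|\Delta_2|$ is at least $2^{-n}/C$. For large $n$ the inequality forces the same for the other one, and then
\[
\big|\gamma_0-\log|\Delta_2/\Delta_1|\big|\le C2^{-(R-1)n}<\tfrac12N^{-D}.
\]
Thus $\gamma_0$ lies in one of at most $2^{Kn}\le N^{1/2}$ fixed intervals of length less than $N^{-D}$. By \eqref{eq:spread} this event has probability at most $CN^{-1/2}$.
\end{proof}

\subsection{Continued fractions}
Now two different pieces are bent differently, and so their projections can be close only at few points.

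\begin{proof}[Proof of Proposition \ref{prop:sep} for a continued fraction system $\Phi$]
Let $A$ be the largest integer occurring in a letter of $\Phi$. For every $j$ we have $q_0=\chi_{\overline w}(q_{-j})$, where $w$ is the first word of $\xi_{-j+1}^0$. Letting $j\to\infty$, we see that $q_0$ is irrational with all partial quotients at most $A$. The same holds for each $q_n$, and in particular $q_n\ge1/(A+1)$.

Suppose that $\omega$ has an $n$-rival, with $n$ large. Since $v$ and $v'$ have the same type, $b_n=b_n'$. If $u=u'$, then \eqref{eq:rival} gives $|\psi_v(0)-\psi_{v'}(0)|\le C2^{-Rn}$, which contradicts Fact \ref{fact:osc}(3). So $u$ and $u'$ are different strings of the same length. As $q_n=\chi_{\overline u}(q_0)$ and $q_n'=\chi_{\overline{u'}}(q_0)$, Fact \ref{fact:cf} yields
\[
|q_n-q_n'|\ge2^{-Cn}.
\]
Let $\Delta:=2^n(c_n-c_n')$, and consider the polynomial
\[
P(x):=\Delta(1+q_nx)(1+q_n'x)+a_nx(1+q_n'x)-a_n'x(1+q_nx).
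\]
It has degree at most $2$ and depends only on $\theta_0$, $n$ and $(u,v,u',v')$. By \eqref{eq:renorm} and \eqref{eq:rival},
\[
|P(x_n)|\le C2^{-(R-1)n}.
\]
On the other hand, $|P(-1/q_n)|=|a_n|\,|q_n-q_n'|/q_n^2\ge2^{-Cn}$. Since $1/q_n\le A+1$, some coefficient of $P$ is at least $2^{-Cn}$ in absolute value. If $|P|\le\eta$ on a subinterval of $[0,1]$ of length $\ell$, then Lagrange interpolation bounds all coefficients of $P$ by $C\eta/\ell^2$. Also, the set where $|P|\le\eta$ has at most two components. Hence there is a constant $K_1$, independent of $R$, such that $x_n$ lies in one of two intervals of length at most $2^{-m}$ determined by $P$, where
\[
m:=\lfloor(R-K_1)n/2\rfloor.
\]
Taking the union over all quadruples, we obtain a set $Z=Z(\theta_0,n)$, made up of at most $2^{Kn+1}$ intervals of length at most $2^{-m}$, such that $x_n\in Z$ whenever $\omega$ has an $n$-rival. Fix $R$ so large that $s(R-K_1)/4>K$. It remains to show that $\Prob(x_n\in Z)\to0$.\newline

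\noindent Write $\Prob(\xi_1^m\mid\mc P_0,t)$ for the conditional probability of the value that $\xi_1^m$ actually takes. As in the proof of Lemma \ref{lem:entropies}(1), its negative logarithm is the $m$-th ergodic sum of $-\log\Prob(\xi_1\mid\mc P_0,t)$, a function with mean $s$. By the ergodic theorem and stationarity, the event
\[
O_n:=\big\{\Prob(\xi_{n+1}^{n+m}\mid\mc P_n,t_n)\le2^{-sm/2}\big\}
\]
has probability tending to $1$.

Condition on $\mc P_n$ and $t_n$, which fixes $Z$. If $x_n$ lies in a given interval of length $2^{-m}$, then the equation $\pi_{\theta_n}(x_n,y_n)=t_n$ confines $y_n$ to an interval of length $C2^{-m}$. By Lemma \ref{lem:words} and Fact \ref{fact:osc}(2), this leaves boundedly many values for $\xi_{n+1}^{n+m}$. Therefore
\[
\Prob\big(O_n\cap\{x_n\in Z\}\big)\le C2^{Kn-sm/2},
\]
and this tends to $0$ by the choice of $R$.
\end{proof}

\section{Proof of the main theorems}

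\subsection{Attractors}
We first treat attractors of systems. This covers Theorem A, in the stronger form announced in the introduction.

\begin{thm}\label{thm:general}
Let $\Phi$ be a system with attractor $E$, and let $\Psi$ be an affine system with attractor $F$. Suppose that $\Phi$ is a continued fraction system, or that $\Phi$ is affine and $\Phi,\Psi$ are polynomially independent. Then \eqref{eq:main} holds for every $C^1$ diffeomorphism $g$ of $\R$.
\end{thm}
\begin{proof}
Let $d:=\max\{0,\dim E+\dim F-1\}$. We first observe that every ergodic magnification process satisfies $s\le d$. Indeed, if $s>0$, then Propositions \ref{prop:main} and \ref{prop:sep} together rule out $f<1$. So $f=1$, and Lemma \ref{lem:entropies}(4) gives $s\le\dim E+\dim F-1$.

By Proposition \ref{prop:tubes} it follows that, for all $\lambda\in(0,\lambda_0]$ and $\eps>0$ and all sufficiently large $N$,
\begin{equation}\label{eq:cover}
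\text{every tube $T(\theta,t^*,N)$ with $\theta\in\Theta_\lambda$ is covered by $2^{(d+\eps)N}$ balls of radius $2^{-N}$.}
\end{equation}

Let $\Gamma:=\{(x,g(x)) : x\in E,\ g(x)\in F\}$, so that $\dim\Gamma=\dim(g(E)\cap F)$. Choose $\Lambda\ge1$ with $1/\Lambda\le|g'|\le\Lambda$ on $[0,1]$. Let $B$ be a ball of small radius $r$ centered at a point $(x^*,g(x^*))$ of $\Gamma$. By Fact \ref{fact:osc}(2), the set $\Gamma\cap B$ is covered by boundedly many sets $\phi_u(E)\times\psi_v(F)$ with $\|\phi_u\|,\|\psi_v\|\in[\lambda_0r/4,r]$. For each such pair of words, the function
\[
(x,y)\mapsto\frac{g'(x^*)\phi_u(x)-\psi_v(y)}{\Lambda r}
\]
equals $\pi_\theta$ plus a constant for some $\theta\in\Theta_\lambda$. Here $\lambda$ depends only on $\Lambda$ and the two systems.

Fix $\eps>0$ and an $N$ for which \eqref{eq:cover} holds. Since $g$ is $C^1$, the function $g'(x^*)x-y$ varies by $o(r)$ on $\Gamma\cap B$, uniformly in $x^*$. So for all sufficiently small $r$, the preimage of $\Gamma\cap B$ in $E\times F$ under $\phi_u\times\psi_v$ lies in a tube $T(\theta,t^*,N)$. Thus $\Gamma\cap B$ is covered by $C2^{(d+\eps)N}$ balls of radius $2^{-N}r$ centered in $\Gamma$, with $C$ independent of $N$. Iterating this covering gives
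\[
\dim\Gamma\le d+\eps+\frac{\log C}{N}.
\]
Now let $N\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
After affine changes of coordinates, which can be absorbed into $g$, both sets are attractors of affine systems with the same ratios as before. Apply Lemma \ref{lem:poly}(1) and Theorem \ref{thm:general}.
\end{proof}

\subsection{Invariant sets}
It remains to enclose an invariant set in an attractor of almost the same dimension.

\begin{proof}[Proof of Theorem B]
We may assume that $E$ and $F$ are non-empty. Let $d_1>d_0>\dim E$. For $m\ge2$ let $I_m$ be the finite set of strings that occur as the first $m$ partial quotients of a point of $E$. By invariance, $E$ is contained in the attractor $E_m$ of the continued fraction system $(\chi_w)_{w\in I_m}$.

The intervals $\chi_w([0,1])$ for $w\in I_m$ meet $E$, have disjoint interiors, and have length comparable to $\|\chi_w\|\le2^{1-m}$. Hence $O(2^{jd_0})$ of them satisfy $2^{-j-1}<\|\chi_w\|\le2^{-j}$, uniformly in $m$. It follows that $\sum_{w\in I_m}\|\chi_w\|^{d_1}\le1$ for large $m$. Then the Hausdorff dimension of $E_m$ is at most $d_1$, and so $\dim E_m\le d_1$ by Fact \ref{fact:osc}(1).

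If $F$ is self-similar, we may assume it is the attractor of an affine system. If instead $F$ is invariant under multiplication by $p$, then it is contained in the attractor of the maps $x\mapsto(x+j)/p^m$, where $j$ ranges over the values of $\lfloor p^my\rfloor$ for $y\in F$. This is an affine system, and by the same count its attractor has dimension at most $\dim F+o(1)$ as $m\to\infty$. Apply Theorem \ref{thm:general} to these attractors, let $m\to\infty$, and then let $d_1\to\dim E$.
\end{proof}

\section{Conclusion}

\noindent We have established Furstenberg's bound \eqref{eq:main} for non-homogeneous self-similar sets with independent algebraic ratios, for almost all choices of ratios, and for continued fraction Cantor sets against arbitrary self-similar sets with the open set condition. Some independence is necessary in Theorem A, as the case $E=F$ shows. In Theorem B its role is taken by the non-linearity of the Gauss map.\newline

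\noindent Sections \ref{sec:mag} and \ref{sec:mainarg} use no arithmetic assumption. Polynomial independence is needed only for the estimate \eqref{eq:spread}, and we do not know whether it can be weakened to the mere absence of a common product of ratios. The examples of Hochman \cite{HochmanAB}, in which an orbit driven by several rotations spends most of its time in a set of box dimension zero, suggest that this would require a different treatment of the slope. We also do not know whether the open set condition can be dropped, or whether Theorem B extends to sets defined by infinitely many partial quotients.

\begin{thebibliography}{99}

\bibitem{AHW} A. Algom, M. Hochman, and M. Wu, \emph{New results on embeddings of self-similar sets via renormalization}, arXiv:2410.19648 (2024).

\bibitem{Austin} T. Austin, \emph{A new dynamical proof of the Shmerkin--Wu theorem}, J. Mod. Dyn. \textbf{18} (2022), 1--11.

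\bibitem{Baker} A. Baker, \emph{Transcendental number theory}, Cambridge University Press, 1975.

\bibitem{BBB} B. Boigelot, J. Brusten, and V. Bruy\`ere, \emph{On the sets of real numbers recognized by finite automata in multiple bases}, Log. Methods Comput. Sci. \textbf{6} (2010), no. 1.

\bibitem{Cobham} A. Cobham, \emph{On the base-dependence of sets of numbers recognizable by finite automata}, Math. Systems Theory \textbf{3} (1969), 186--192.

\bibitem{EFS} M. Einsiedler, L. Fishman, and U. Shapira, \emph{Diophantine approximations on fractals}, Geom. Funct. Anal. \textbf{21} (2011), 14--35.

\bibitem{Falconer} K. Falconer, \emph{Techniques in fractal geometry}, Wiley, 1997.

\bibitem{FHR} D.-J. Feng, W. Huang, and H. Rao, \emph{Affine embeddings and intersections of Cantor sets}, J. Math. Pures Appl. \textbf{102} (2014), 1062--1079.

\bibitem{Furstenberg} H. Furstenberg, \emph{Intersections of Cantor sets and transversality of semigroups}, Problems in analysis, Princeton University Press, 1970, pp. 41--59.

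\bibitem{GP} D. Gatzouras and Y. Peres, \emph{Invariant measures of full dimension for some expanding maps}, Ergodic Theory Dynam. Systems \textbf{17} (1997), 147--167.

\bibitem{HMS} P. Hieronymi, S. Manthe, and C. Schulz, \emph{A Cobham theorem for scalar multiplication}, arXiv:2407.15118 (2024).

\bibitem{Hochman} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. (2) \textbf{180} (2014), 773--822.

\bibitem{HochmanAB} M. Hochman, \emph{On the dimension of $\alpha\beta$-sets}, preprint (2024).

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. (2) \textbf{175} (2012), 1001--1059.

\bibitem{JP} O. Jenkinson and M. Pollicott, \emph{Computing the dimension of dynamically defined sets: $E_2$ and bounded continued fractions}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 1429--1445.

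\bibitem{JR} T. Jordan and A. Rapaport, \emph{Dimension of ergodic measures projected onto self-similar sets with overlaps}, Proc. Lond. Math. Soc. (3) \textbf{122} (2021), 191--206.

\bibitem{Krebs} T. Krebs, \emph{A more reasonable proof of Cobham's theorem}, Internat. J. Found. Comput. Sci. \textbf{32} (2021), 203--207.

\bibitem{PS} Y. Peres and P. Shmerkin, \emph{Resonance between Cantor sets}, Ergodic Theory Dynam. Systems \textbf{29} (2009), 201--221.

\bibitem{Shmerkin} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. (2) \textbf{189} (2019), 319--391.

\bibitem{SW} D. Simmons and B. Weiss, \emph{Random walks on homogeneous spaces and Diophantine approximation on fractals}, Invent. Math. \textbf{216} (2019), 337--394.

\bibitem{Wu} M. Wu, \emph{A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math. (2) \textbf{189} (2019), 707--751.

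\end{thebibliography}
\end{document}
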